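\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\cross}{cr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\begin{document}

\title{Area law for random graph states at fixed bond dimension}
\author{Claude}
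\date{Autonomous unpublished manuscript}

\begin{abstract}
We study pure states obtained by contracting independent random tensors along the edges of a graph. When the bond dimension $N$ tends to infinity on a given graph, their entanglement entropy is known to be determined by the size $|\partial S|$ of a minimum cut. We prove that this law, the discrete Ryu--Takayanagi formula, survives when $N$ is fixed and the graph is arbitrarily large: the average entropy lies between $|\partial S|(\log N-C)$ and $|\partial S|\log N$, with an exponential bound on deviations. The only geometric assumption is a uniform percolation condition, and $C$ does not depend on the size of the graph. The result applies to Euclidean lattices of dimension at least two, to hyperbolic tilings and to all Cayley graphs of superlinear growth. The tensors are not reweighted by the norm of the state, and no replica limit is used. We also show that on the square lattice the entropy stays bounded if the edges are weakly entangled. This establishes both phases of the entanglement transition predicted by Vasseur, Potter, You and Ludwig.
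\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The entanglement entropy of a many-body state is often governed by geometry. For many ground states it grows like the area of the surface between the two parts of the system \cite{ECP10}. In holography, the Ryu--Takayanagi formula \cite{RT06} equates it with the area of a minimal surface.

Random states attached to a graph provide a setting in which such laws can be proved. Collins, Nechita and \.Zyczkowski \cite{CNZ10,CNZ13} placed a maximally entangled state of dimension $N$ on each edge and a Haar unitary at each vertex. They showed that the average entropy of a marginal $\rho_S$ is $|\partial S|\log N-h_{\Gamma,S}+o(1)$ as $N\to\infty$, where the area $|\partial S|$ is a maximal flow, or equivalently a minimum cut. Hayden et al.\ \cite{HNQ16} obtained the same leading term for \emph{random tensor networks}, in which the inner vertices are projected on random vectors. These have become a standard model of holography, and their large $N$ limit has been analyzed in detail \cite{Has17,CLP24,FLN24,XFQT26}.

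In all these results the graph is fixed, or $N$ has to grow with it. An extended physical system presents the opposite situation: the local dimension is fixed and the graph is large. The obstacle there is the normalization of the state. For complex Gaussian tensors on $k$ vertices of degree $\Delta$, the squared norm $Z$ satisfies $\E Z=1$ and $\E Z^2\geq(1+N^{-\Delta})^k$. Moment computations therefore stop describing the normalized state once $k$ exceeds a power of $N$.

Vasseur, Potter, You and Ludwig \cite{VPYL19} addressed this regime with a replica limit. They predicted that in two dimensions the entropy scales like the minimum cut above a finite threshold of entanglement per edge, and stays bounded below it. This transition has been studied numerically and by extrapolation in the number of replicas \cite{LC21,NKA26,EbG26}. To our knowledge, the existence of its entangled phase has not been proved.

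The closest rigorous result is due to McGinley, Ho and Malz \cite{MHM24}. For two-dimensional networks of constant bond dimension, they bound the entropy from below in terms of self-avoiding walks. Their average is taken over measurement outcomes with Born weights. This multiplies the law of the tensors by $Z$, which cancels the denominator. The tensors are then no longer independent, and numerically even the critical exponents of the two kinds of ensembles differ \cite{NKA26}.

Here we treat independent tensors on graphs of arbitrary geometry. For every $N$ we prove an area law of the form
\begin{equation}\label{eq:intro}
|\partial S|\,(\log N-C)\;\leq\;\E H(\rho_S)\;\leq\;|\partial S|\log N .
\end{equation}
We only assume that, when a fixed small fraction of the edges is deleted at random, the two parts of the system stay connected to each other, and each vertex to one of them, with probability bounded below. The constant $C$ depends on these two numbers and not on the graph. A correction proportional to $|\partial S|$ is in general unavoidable, and without some geometric assumption \eqref{eq:intro} is false.

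The theorem allows edges of different dimensions and generic edge states, and it bounds large deviations at fixed $N$; these three extensions were asked for in \cite{CNZ13}. It also holds with Born weights, which takes that case beyond two dimensions. We complement it with a bound on the entropy for weakly entangled edges, so that both phases predicted in \cite{VPYL19} are obtained.

Several ideas in the proof come from earlier work. Splitting each random projector into its mean and a fluctuation goes back to \cite{CW23,CGB23}, and was combined with domain walls in \cite{MHM24}. Fractional moments are borrowed from the theory of Anderson localization \cite{AM93}; they also appear, together with inverse moments, in a recent study of locality in random PEPS \cite{Bath26}. Our count of surfaces adapts the converse of the Peierls argument found by Easo, Severo and Tassion \cite{EST24}. We add two ingredients. The first is an estimate in which only the tensors touching a surface are resampled, so that the rest of the network cancels between numerator and denominator. The second is an inclusion--exclusion formula which reduces the state to such terms without using planarity.

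The model is described in Section \ref{sec:model}. Section \ref{sec:surfaces} defines boundary surfaces and counts them. Section \ref{sec:peierls} contains the main estimate, from which the area law is deduced in Section \ref{sec:main}. Examples are given in Section \ref{sec:examples}, and the entanglement transition is treated in Section \ref{sec:weak}.

\section{Random graph states with measured vertices}\label{sec:model}

Let $\Gamma=(V,E)$ be a finite graph, possibly with loops and multiple edges. Its vertices are divided into three classes, $V=M\sqcup S\sqcup T$: the \emph{bulk} (or measured) vertices, the \emph{surviving} ones and the \emph{traced} ones. The elements of $S\cup T$ are called \emph{terminals}. We always assume that some path joins $S$ to $T$.

An edge $e$ carries a copy of $\C^{N_e}$ at each of its ends, and a unit vector $\phi_e\in\C^{N_e}\otimes\C^{N_e}$ called its \emph{link}. For $X\subset V$, let $\H_X$ be the tensor product of the spaces attached to the vertices of $X$. The bulk vertices carry independent random vectors $g_v\in\H_v$, the \emph{tensors}. With $\Phi=\bigotimes_e\phi_e$, we define
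\begin{equation}\label{eq:state}
\Psi=\Big(\bigotimes_{v\in M}\langle g_v|\Big)\Phi\in\H_S\otimes\H_T,\qquad Z=\|\Psi\|^2,\qquad \rho_S=\frac1Z\Tr_T\proj{\Psi}.
\end{equation}
The links may be deterministic, or random and independent of each other and of the tensors. If $\sigma_e$ is the reduced state of $\phi_e$ on one end, we put
\[
h_e=-\log\E\Tr\sigma_e^2\geq0,\qquad h(K)=\sum_{e\in K}h_e\quad(K\subset E).
\]
A maximally entangled link has $h_e=\log N_e$.

We write $H_q$ for the R\'enyi entropies, which are nonincreasing in $q$, and $H=H_1$ for the von Neumann entropy. In terms of the Hilbert--Schmidt norm, $H_2(\rho)=-2\log\|\rho\|_2$.

\begin{definition}
Let $a,b\geq1$. A random vector $g$ is \emph{admissible} with constants $a,b$ if
\begin{itemize}
\item[(A1)] $\E\proj{g}=I$;
\item[(A2)] $\E|\langle g,Ag\rangle-\Tr A|^2\leq a\|A\|_2^2$ for every operator $A$;
\item[(A3)] $\E|\langle g,x\rangle|^{-1/2}\leq b$ for every unit vector $x$.
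\end{itemize}
\end{definition}

Throughout the paper all tensors are admissible with the same constants $a,b$. The usual ensembles qualify.

\begin{proposition}\label{prop:ensembles}
The following are admissible with absolute constants, in every dimension: standard complex Gaussian vectors, standard real Gaussian vectors, and the vector of entries of $\sqrt d\,U$, where $U$ is a Haar unitary of size $d$.
\end{proposition}

\begin{proof}
Condition (A1) is clear. For Gaussian vectors, Wick's formula gives (A2) with $a=1$ in the complex case and $a=2$ in the real case. Also, the real or the imaginary part of $\langle g,x\rangle$ is a centered Gaussian of variance at least $1/2$, which gives (A3).

Consider the unitary case, with $d\geq2$ since $d=1$ is trivial. We have $\langle g,Ag\rangle=d\Tr[A'(U\otimes\bar U)]$, where $A'$ is a rearrangement of the entries of $A$. The representation $U\otimes \bar U$ is the sum of the trivial one and an irreducible one of dimension $d^2-1$. Schur orthogonality gives (A2) with $a=d^2/(d^2-1)\leq4/3$.

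For (A3) we use the following Khinchin inequality. If $\xi_i$ are independent uniform phases and $\alpha_i\geq0$, then
\begin{equation}\label{eq:khinchin}
\E\Big|\sum_i\alpha_i\xi_i\Big|^{-1/2}\leq C_0\Big(\sum_i\alpha_i^2\Big)^{-1/4}
\end{equation}
with $C_0$ absolute. To see this, let $\sum\alpha_i^2=1$. If some $\alpha_i\geq1/2$, condition on the other phases and use $\sup_{z\in\C}\E|z+\xi_i|^{-1/2}<\infty$. Otherwise, recall that the Bessel function satisfies $|J_0(u)|\leq(1+cu^2)^{-1/4}$ for some $c>0$. The characteristic function of the real part of the sum is then bounded by
\[
\prod_i(1+c\alpha_i^2u^2)^{-1/4}\leq\prod_i(1+cu^2/4)^{-\alpha_i^2}=(1+cu^2/4)^{-1}.
\]
So the real part has a bounded density, and \eqref{eq:khinchin} follows.

Let $s_i$ be the singular values of $x$ viewed as a matrix, so that $\sum s_i^2=1$. By Haar invariance, $\langle g,x\rangle$ has the law of $\sum_i s_i\sqrt d\,|U_{ii}|\,\xi_i$, with phases independent of $U$. By \eqref{eq:khinchin} and convexity, $\E|\langle g,x\rangle|^{-1/2}\leq C_0\,\E(d|U_{11}|^2)^{-1/4}$. This is at most $4C_0/3$, because $d|U_{11}|^2$ has a density bounded by $1$.
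\end{proof}

Complex Gaussian tensors give the model of \cite{VPYL19}. They also give that of \cite{HNQ16}, since $\rho_S$ does not depend on the norms $\|g_v\|$. To recover the graph states of \cite{CNZ13}, join each output subsystem of a vertex $v$ to a new terminal by a maximally entangled link, and let $g_v$ consist of the entries of $\sqrt d\,\bar U_v$. In that special case $Z=1$.

We shall often contract only some of the tensors. For $R\subset M$ put
\[
\Psi_R=\Big(\bigotimes_{v\in R}\langle g_v|\Big)\Phi\in\H_{V\setminus R},\qquad Z_R=\|\Psi_R\|^2,
\]
and let $\E_R$ be the conditional expectation given the links and the tensors in $R$.

\begin{lemma}\label{lem:norm}
For every $R\subset M$,
\[
\E_RZ=Z_R,\qquad \E_RZ^{-1/4}\leq b^{|M\setminus R|}Z_R^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $v\in M\setminus R$. The Schmidt decomposition of $\Psi_R$ with respect to $\H_v$ gives
\[
Z_{R\cup\{v\}}=Z_R\sum_i\lambda_i|\langle g_v,x_i\rangle|^2 ,
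\]
where the probability vector $(\lambda_i)$ and the unit vectors $x_i$ do not depend on $g_v$. By (A1) the sum has mean $1$. By convexity and (A3), its power $-1/4$ has mean at most $b$. Now add the vertices of $M\setminus R$ one at a time.
\end{proof}

Since $Z_\emptyset=1$, we get $\E Z=1$ and $Z>0$ almost surely. The \emph{Born law} is defined by $\E^{\mathrm{Born}}f=\E[Zf]$. For complex Gaussian tensors it describes the state left by measuring each bulk vertex in an independent Haar basis. The symbols $\E$ and $\P$ always refer to independent tensors.

\section{Defining and counting boundary surfaces}\label{sec:surfaces}

\begin{definition}
A \emph{cutset} is a set of edges which meets every path from $S$ to $T$. The \emph{area} $|\partial S|$ is the least cardinality of a cutset. We denote by $\K$ the family of all nonempty unions of inclusion-minimal cutsets.
\end{definition}

By the max-flow min-cut theorem and \cite[Theorem 5.2]{CNZ13}, this area agrees with the one defined there. Expanding the links of a cutset $\gamma$ in their Schmidt bases shows that, for every choice of tensors,
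\begin{equation}\label{eq:rank}
\operatorname{rk}\rho_S\leq\prod_{e\in\gamma}\operatorname{rk}\sigma_e .
\end{equation}

At fixed $N$ all cutsets matter, and we need to know that there are not too many of them. In bond percolation $\P_p$, each edge is open with probability $p$ and closed otherwise, independently. We write $\lr$ for connection by an open path. We use Harris' inequality, which says that increasing events are positively correlated \cite{Gri99}.

\begin{definition}\label{def:perc}
Let $p,\theta\in(0,1)$. The partition $\{S,T\}$ is \emph{$(p,\theta)$-percolating} if
\[
\P_p(S\lr T)\geq\theta\qquad\text{and}\qquad\P_p(v\lr S\cup T)\geq\theta\quad\text{for all }v\in M.
\]
\end{definition}

\begin{theorem}\label{thm:count}
If the partition is $(p,\theta)$-percolating, then
\[
\sum_{K\in\K}\kappa^{-|K|}\leq1,\qquad\text{where}\quad \kappa=\frac1{1-p}\Big(\frac{2}{p\theta^2}\Big)^{6/\theta^2}.
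\]
\end{theorem}

The analogous bound for single minimal cutsets is due to Easo, Severo and Tassion \cite{EST24}. The next lemma and its proof are theirs; we include the short argument.

\begin{lemma}\label{lem:chain}
Let $Q$ be a finite connected graph and $A$ a nonempty set of vertices with $\P_p(x\lr A)\geq\vartheta>0$ for every vertex $x$. Then, for every vertex $o$,
\[
\P_p(o\lr x\text{ for all }x\in A)\geq(p\vartheta/2)^{3|A|/\vartheta}.
\]
\end{lemma}

\begin{proof}
We build sets $O_i=\{x_1,\dots,x_i\}$, starting with $x_1=o$. Call $x$ good if $\P_p(x\lr O_i)\geq\vartheta/2$. If all vertices are good, stop. Otherwise choose a vertex $x_{i+1}$ which is not good but has a good neighbor. By Harris' inequality,
\[
p\vartheta/2\leq\P_p(x_{i+1}\lr O_i)<\vartheta/2 .
\]
Let $O_k$ be the final set, and let $n_i\leq|A|$ be the number of open clusters meeting both $O_i$ and $A$. The mean of $n_1$ is at least $\vartheta$. The increment $n_{i+1}-n_i$ is the indicator that $x_{i+1}$ is connected to $A$ and not to $O_i$, so its mean is at least $\vartheta/2$. Hence $k\leq2|A|/\vartheta$.

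The event in the statement occurs if each $x_{i+1}$ is connected to $O_i$ and each point of $A$ is connected to $O_k$. By Harris' inequality, this has probability at least $(p\vartheta/2)^{k+|A|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $\Net$ be the network obtained by merging $S$ into one vertex $s$ and $T$ into one vertex $t$. It is connected and has the same cutsets as $\Gamma$. By Harris' inequality, every vertex $x$ of $\Net$ satisfies
\begin{equation}\label{eq:both}
\P_p(x\lr s)\geq\theta^2,\qquad \P_p(x\lr t)\geq\theta^2 .
\end{equation}
We construct disjoint events $\mathcal E_K$, $K\in\K$, with $\P_p(\mathcal E_K)\geq\kappa^{-|K|}$.

Call \emph{cells} the connected components of $\Net$ after deletion of $K$. The vertices $s$ and $t$ lie in different cells. For a cell $Q$, let $A_Q$ be the nonempty set of its vertices which are endpoints of edges of $K$, and let $A_Q^+=A_Q\cup(Q\cap\{s,t\})$. Define $\mathcal E_K$ as the event that all edges of $K$ are closed and that, for each cell $Q$, all points of $A^+_Q$ are joined by open paths inside $Q$.

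One of $s,t$ lies outside $Q$, and a path from $x\in Q$ to that vertex must first reach $A_Q$ inside $Q$. By \eqref{eq:both}, Lemma \ref{lem:chain} applies to $Q$ and $A_Q$ with $\vartheta=\theta^2$. We take for $o$ the point of $Q\cap\{s,t\}$ if there is one. Different cells are independent and $\sum_Q|A_Q|\leq2|K|$, so
\[
\P_p(\mathcal E_K)\geq(1-p)^{|K|}(p\theta^2/2)^{6|K|/\theta^2}=\kappa^{-|K|}.
\]

To prove disjointness, we show that on $\mathcal E_K$ the set $K$ is the union of all closed minimal cutsets. It is contained in this union because $K\in\K$. Conversely, let $\gamma$ be a closed minimal cutset. By minimality, $\gamma$ is the set of edges between two complementary connected sets $V_s\ni s$ and $V_t\ni t$. Suppose that some $e\in\gamma$ is not in $K$. Then $e$ lies inside a cell $Q$. The set $A_Q^+$ is contained in one open cluster, hence in one side of $\gamma$. By symmetry, say $A_Q^+\subset V_s$; in particular $t\notin Q$. One endpoint of $e$ is in $Q\cap V_t$, and it can be joined to $t$ by a path in $V_t$. This path has to leave $Q$, so it visits $A_Q\subset V_s$, a contradiction.
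\end{proof}

\section{An estimate independent of the volume}\label{sec:peierls}

The result of this section holds for every graph.

\begin{theorem}\label{thm:peierls}
For any graph, links and admissible tensors,
\begin{equation}\label{eq:peierls}
\E\exp\Big(-\frac{H_2(\rho_S)}{10}\Big)\leq\sum_{K\in\K}(4ab^2)^{|K|}\exp\Big(-\frac{h(K)}{10}\Big).
\end{equation}
The same inequality holds for $\E^{\mathrm{Born}}$.
\end{theorem}

Write $\proj{g_v}=I+F_v$. Given disjoint sets $X,Y\subset M$, let $R=M\setminus(X\cup Y)$ and define an operator on $\H_S$ by
\[
W_{X,Y}=\Tr_{M\cup T}\Big[\Big(\bigotimes_{v\in X}F_v\otimes\bigotimes_{v\in R}\proj{g_v}\otimes I_{Y\cup S\cup T}\Big)\proj{\Phi}\Big].
\]
Thus the vertices of $X$ carry their fluctuation, those of $Y$ carry their mean, and the others are left unchanged. In particular $W_{\emptyset,\emptyset}=Z\rho_S$. Let $E(X,Y)$ be the set of edges joining $X\cup S$ to $Y\cup T$.

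\begin{lemma}\label{lem:key}
For all disjoint $X,Y\subset M$,
\[
\E\Big(\frac{\|W_{X,Y}\|_2}{Z}\Big)^{1/5}\leq a^{|X|}\,b^{|X|+|Y|}\exp\Big(-\frac{h(E(X,Y))}{10}\Big).
\]
The same inequality holds for $\E^{\mathrm{Born}}$.
\end{lemma}

\begin{proof}
We condition on the links and on the tensors in $R$. Let $\tau=\Tr_{Y\cup T}\proj{\Psi_R}$, a positive operator on $\H_S\otimes\H_X$ of trace $Z_R$. Then
\[
W:=W_{X,Y}=\Tr_X\Big[\Big(\bigotimes_{v\in X}F_v\Big)\tau\Big].
\]
By (A2), the quadratic form $A\mapsto\E|\Tr F_vA|^2$ is given by a positive operator of norm at most $a$ on the Hilbert--Schmidt space of $\H_v$. By independence, the corresponding form for $\bigotimes_{v\in X}F_v$ is given by the tensor product of these operators. Applying this to each matrix entry of $W$ and summing, we find
\[
\E_R\|W\|_2^2\leq a^{|X|}\|\tau\|_2^2 .
\]

An edge of $E(X,Y)$ has no endpoint in $R$, so its link is a tensor factor of $\Psi_R$. Exactly one of its ends is traced out in $\tau$. Hence $\tau=\tau'\otimes\bigotimes_{e\in E(X,Y)}\sigma_e$, where $\tau'$ is positive with trace $Z_R$. Setting $\Pi=\prod_{e\in E(X,Y)}\Tr\sigma_e^2$, we obtain
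\begin{equation}\label{eq:numerator}
\E_R\|W\|_2^2\leq a^{|X|}\,\Pi\,Z_R^2 .
\end{equation}

Since $\frac1{10}+\frac45\leq1$, H\"older's inequality, \eqref{eq:numerator} and Lemma \ref{lem:norm} give
\[
\E_R\big[\|W\|_2^{1/5}Z^{-1/5}\big]\leq\big(\E_R\|W\|_2^2\big)^{1/10}\big(\E_RZ^{-1/4}\big)^{4/5}\leq\big(a^{|X|}\Pi\big)^{1/10}\,b^{4(|X|+|Y|)/5}.
\]
The uncontrolled quantity $Z_R$ has cancelled. It remains to average over the links, using $\E\,\Pi^{1/10}\leq(\E\,\Pi)^{1/10}$.

For the Born law, the same argument gives
\[
\E_R\big[\|W\|_2^{1/5}Z^{4/5}\big]\leq\big(\E_R\|W\|_2^2\big)^{1/10}(\E_RZ)^{4/5}\leq\big(a^{|X|}\Pi\big)^{1/10}Z_R .
\]
We conclude in the same way, since $Z_R$ has mean $1$ given the links.
\end{proof}

The lemma is useful only when $|X|+|Y|$ is comparable to $|E(X,Y)|$. Expanding at all vertices would cost a factor exponential in $|M|$. We therefore regroup the expansion before taking norms.

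\begin{proof}[Proof of Theorem \ref{thm:peierls}]
Call a subset $U\subset M$ a \emph{marking}, and put $W_U=W_{U,M\setminus U}$ and $\cross(U)=E(U,M\setminus U)$. Expanding $\proj{g_v}=I+F_v$ at the vertices of $R$ gives
\begin{equation}\label{eq:resum}
W_{X,Y}=\sum_{X\subset U\subset M\setminus Y}W_U .
\end{equation}

For $D\subset E$, let $f(D)=1$ if $D$ is a cutset and $f(D)=0$ otherwise. Taking the product over all minimal cutsets $\gamma$ and expanding it, we get
\[
f(D)=1-\prod_\gamma\big(1-\mathbf 1_{\gamma\subset D}\big)=\sum_{K\in\K}c_K\mathbf 1_{K\subset D}
\]
for some integers $c_K$. By M\"obius inversion, $c_K=\sum_{D\subset K}(-1)^{|K\setminus D|}f(D)$, so $|c_K|\leq2^{|K|}$. For every marking, $\cross(U)$ is a cutset. Therefore
\[
Z\rho_S=\sum_Uf(\cross(U))\,W_U=\sum_{K\in\K}c_K\sum_{U:\,K\subset\cross(U)}W_U .
\]

The condition $K\subset\cross(U)$ involves only the bulk endpoints of $K$. Let $\mathcal P(K)$ be the set of partitions $(X,Y)$ of these endpoints for which $K\subset E(X,Y)$. By \eqref{eq:resum},
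\begin{equation}\label{eq:decomposition}
Z\rho_S=\sum_{K\in\K}c_K\sum_{(X,Y)\in\mathcal P(K)}W_{X,Y}.
\end{equation}
Each edge of $K$ has exactly one end in $X\cup S$, and these ends determine the partition. Hence $|\mathcal P(K)|\leq2^{|K|}$ and $|X|,|Y|\leq|K|$.

Divide \eqref{eq:decomposition} by $Z$, and use the triangle inequality and the subadditivity of $u\mapsto u^{1/5}$. Lemma \ref{lem:key} then yields, under either law,
\[
\E\|\rho_S\|_2^{1/5}\leq\sum_{K\in\K}2^{|K|/5}\,2^{|K|}\,(ab^2)^{|K|}\exp(-h(K)/10).
\]
Since $\|\rho_S\|_2^{1/5}=\exp(-H_2(\rho_S)/10)$, this proves \eqref{eq:peierls}.
\end{proof}

\section{A general area law at fixed dimension}\label{sec:main}

We can now prove the main result. It says that the min-cut formula holds on a graph of any size, once the capacity of each edge is lowered by a constant.

\begin{theorem}[Area law at fixed dimension]\label{thm:main}
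Let the partition $\{S,T\}$ be $(p,\theta)$-percolating, and put $C=10\log(4ab^2\kappa)$, with $\kappa$ as in Theorem \ref{thm:count}. Assume that $h_e\geq C$ for all edges, and let
\[
\mathcal A=\min_{\gamma\text{ cutset}}\ \sum_{e\in\gamma}(h_e-C).
\]
Then, for all $q\in[0,2]$ and $u\geq0$,
\[
\mathcal A\leq\E H_q(\rho_S)\leq\min_{\gamma\text{ cutset}}\sum_{e\in\gamma}\log N_e,\qquad \P\big(H_q(\rho_S)\leq\mathcal A-u\big)\leq\exp(-u/10).
\]
The same statements hold under the Born law.
\end{theorem}

\begin{proof}
The upper bound is \eqref{eq:rank}. Every $K\in\K$ contains a cutset and all the numbers $h_e-C$ are nonnegative, so $h(K)-C|K|\geq\mathcal A$. Theorems \ref{thm:peierls} and \ref{thm:count} give
\[
\E\exp\Big(-\frac{H_2(\rho_S)}{10}\Big)\leq\sum_{K\in\K}\kappa^{-|K|}\exp\Big(-\frac{h(K)-C|K|}{10}\Big)\leq\exp\Big(-\frac{\mathcal A}{10}\Big).
\]
The claims follow from $H_q\geq H_2$ and the inequalities of Jensen and Markov.
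\end{proof}

\begin{corollary}\label{cor:main}
Let the partition be $(p,\theta)$-percolating, and let all links be maximally entangled of dimension $N$. Then \eqref{eq:intro} holds for every $N$. Moreover, with probability at least $1-\exp(-|\partial S|)$,
\[
0\leq|\partial S|\log N-H_q(\rho_S)\leq(C+10)\,|\partial S|\qquad\text{for all }q\in[0,2].
\]
\end{corollary}

\begin{proof}
If $\log N\geq C$, apply Theorem \ref{thm:main} with $q=2$ and $u=10|\partial S|$, and use \eqref{eq:rank}. Otherwise the lower bounds on the entropy are trivial.
\end{proof}

The order of the correction cannot be improved in general. Take $m$ disjoint paths from $S$ to $T$, each with one bulk vertex carrying a complex Gaussian tensor. This partition is $(1/2,1/4)$-percolating and has area $m$. By Page's formula \cite{Page93}, the average entropy is $m(\log N-1/2+o(1))$ as $N\to\infty$.

Nor can the geometric assumption be dropped. For a single path with $k$ bulk vertices, $\Psi$ is proportional to a product of $k$ independent random matrices. For real Gaussian tensors the Lyapunov exponents are distinct \cite{New86}. Hence $H(\rho_S)\to0$ as $k\to\infty$ for every fixed $N$, although $|\partial S|=1$.

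\section{Some examples}\label{sec:examples}

Let $G$ be an infinite, connected, locally finite graph and $\Lambda$ a finite set of its vertices. We take $M=\Lambda$, keep the edges inside $\Lambda$, and let each edge leaving $\Lambda$ end at a terminal of its own. Then $\Psi$ is a state on the boundary of $\Lambda$.

\begin{corollary}\label{cor:infinite}
Suppose that $\theta_0=\inf_v\P_p(v\lr\infty)$ is positive in $G$ for some $p<1$. For every $r\geq1$ there is a constant $C=C(p,\theta_0,r,a,b)$ such that Theorem \ref{thm:main} and Corollary \ref{cor:main} hold for all finite $\Lambda$ and all partitions of the terminals in which some path of length at most $r$ joins $S$ to $T$.
\end{corollary}

\begin{proof}
An infinite open path starting in $\Lambda$ uses an edge leaving $\Lambda$. So the partition is $(p,\min(\theta_0,p^r))$-percolating.
\end{proof}

The assumption on $G$ holds for every quasi-transitive graph of superlinear growth \cite{DGRSY20}, and in particular for Cayley graphs of such growth.

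\subsection*{Euclidean lattices}
Let $\Lambda$ be a box in $\Z^d$, $d\geq2$, with sides at least $2$. The vertices adjacent to terminals form a connected set, so we can take $r=3$ for \emph{every} partition of the terminals into two nonempty parts. Thus \eqref{eq:intro} holds for all boundary regions, connected or not, with $C=C(d,a,b)$.

This has a consequence for numerical contraction. A unit vector of Schmidt rank $\chi$ has squared overlap at most $\sqrt\chi\,\|\rho_S\|_2$ with $\Psi/\|\Psi\|$, by the Cauchy--Schwarz inequality. So for $\log N>C+10$, with high probability, an approximation of the boundary state with constant fidelity needs $\chi$ exponential in $|\partial S|$.

\subsection*{Hyperbolic tilings}
Let $G$ be a regular tiling of the hyperbolic plane by $n$-gons, and let $\Lambda$ and its complement be connected. Consecutive terminals are joined along a face, so we can take $r=n$ for every partition. The area $|\partial S|$ is the length of the shortest dual curves separating $S$ from $T$. Corollary \ref{cor:infinite} is then the Ryu--Takayanagi formula of \cite{HNQ16}, with relative error $O(1/\log N)$ uniformly in the cutoff $\Lambda$ and in the region $S$.

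\subsection*{Graph states and generic links}
Suppose that the bulk is connected and that every bulk vertex is adjacent to a terminal. This is the case for the graph states of \cite{CNZ13} on connected graphs, and for random PEPS. Some path of length at most $3$ joins $S$ to $T$, so every partition is $(1/2,1/8)$-percolating. For the ensembles of Proposition \ref{prop:ensembles}, the constant $C$ is then absolute.

The dimensions $N_e$ in Theorem \ref{thm:main} may differ from edge to edge. The links may also be Haar random: then $\E\Tr\sigma_e^2=2N_e/(N_e^2+1)$, so $h_e\geq\log N_e-\log2$, and the area law holds with $C+\log2$ in place of $C$.

\section{Weak links and the entanglement transition}\label{sec:weak}

We now show that the min-cut formula fails when the links are weakly entangled. In this section the links are deterministic and the bulk vertices have degree at most $\Delta$.

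An edge is \emph{inner} if both its ends are in $M$. The \emph{depth} of an inner edge $e$ is the least size of a connected set of inner edges which contains $e$ and touches a vertex adjacent to a terminal. All other edges have depth $0$. We put
\[
\varepsilon=(36\Delta b^2)^{-5},\qquad h_0=\varepsilon^2,
\]
and say that the links are \emph{weak} if $h_e\leq h_0$ for every inner edge.

In that case the largest eigenvalue of $\sigma_e$ is at least $\Tr\sigma_e^2\geq1-\varepsilon^2$. So we can write $\phi_e=\phi_e^0+\phi_e^1$, where $\phi^0_e$ is the leading Schmidt term, $\|\phi_e^0\|\geq1/2$ and $\|\phi_e^1\|\leq\varepsilon$. To \emph{sever} $e$ is to replace its link by the product vector $\phi^0_e/\|\phi_e^0\|$. The links remain weak after this operation.

We compare states by the trace distance of their normalized projectors,
\[
\delta(x,y)=\frac{\|x\wedge y\|}{\|x\|\,\|y\|},\qquad\text{where}\quad\|x\wedge y\|^2=\|x\|^2\|y\|^2-|\langle x,y\rangle|^2 .
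\]

\begin{lemma}\label{lem:sever}
Let the links be weak, and let $\Psi'$ be obtained from $\Psi$ by severing an inner edge $e$, keeping the same tensors. Then $\E\,\delta(\Psi,\Psi')\leq4\cdot2^{-\dep(e)}$.
\end{lemma}

\begin{proof}
For a set $\omega$ of inner edges, let $\Psi^\omega$ be the vector \eqref{eq:state} with $\phi^1$ on $\omega$ and $\phi^0$ on the other inner edges. Then $\Psi=\sum_\omega\Psi^\omega$ and $\|\phi_e^0\|\,\Psi'=\sum_{\omega\not\ni e}\Psi^\omega$. Since $\Psi'\wedge\Psi'=0$,
\[
\|\phi_e^0\|\,\Psi\wedge\Psi'=\sum_{\omega\ni e,\ \omega'\not\ni e}\Psi^\omega\wedge\Psi^{\omega'}.
\]
We group the terms according to the connected component $J$ of $e$ in $\omega\cup\omega'$, and to the sets $\eta=\omega\cap J$ and $\eta'=\omega'\cap J$. Let $V(J)$ be the vertex set of $J$. The inner edges which do not touch $V(J)$ are unconstrained, and summing over them restores their links. This gives
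\begin{equation}\label{eq:wedge}
\|\phi_e^0\|\,\Psi\wedge\Psi'=\sum_{J\ni e}\ \sum_{\substack{\eta\cup\eta'=J\\ e\in\eta\setminus\eta'}}\Psi^{J,\eta}\wedge\Psi^{J,\eta'} .
\end{equation}
Here $\Psi^{J,\eta}$ has $\phi^1$ on $\eta$, has $\phi^0$ on the other inner edges touching $V(J)$, and has the original links elsewhere.

If no vertex of $V(J)$ is adjacent to a terminal, all edges leaving $V(J)$ carry product vectors. The contraction at $V(J)$ then produces only a scalar. So $\Psi^{J,\eta}$ and $\Psi^{J,\eta'}$ are multiples of the same vector, and their wedge product vanishes. Only sets with $|J|\geq\dep(e)$ remain in \eqref{eq:wedge}.

Fix such a set and let $R=M\setminus V(J)$. The number $Z_R$ is the same for $\Psi$ and $\Psi'$, because $e$ has both ends outside $R$. Contract only the tensors of $R$ in $\Psi^{J,\eta}$. The resulting vector is obtained from $\Psi_R$ by two operations. The links inside $V(J)$, which are tensor factors, are replaced by $\phi^0$ or $\phi^1$. On each inner edge leaving $V(J)$, an orthogonal projection is applied to the end lying in $V(J)$. Hence, by (A1),
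\[
\E_R\|\Psi^{J,\eta}\|^2\leq\varepsilon^{2|\eta|}Z_R .
\]
Apply H\"older's inequality with exponents $10,10,\frac52,\frac52$, and Lemma \ref{lem:norm} to both $\Psi$ and $\Psi'$. Again $Z_R$ cancels:
\[
\E_R\Big(\frac{\|\Psi^{J,\eta}\|\,\|\Psi^{J,\eta'}\|}{\|\Psi\|\,\|\Psi'\|}\Big)^{1/5}\leq\varepsilon^{(|\eta|+|\eta'|)/5}\,b^{4|V(J)|/5}\leq\big(b^2\varepsilon^{1/5}\big)^{|J|}.
\]

Each edge is adjacent to at most $2\Delta$ inner edges. By the standard bound on lattice animals, at most $(6\Delta)^k$ connected sets of $k$ inner edges contain $e$. Each of them admits at most $3^k$ pairs $(\eta,\eta')$. Since $\delta\leq1$,
\[
\E\,\delta\leq\E\,\delta^{1/5}\leq2\sum_{k\geq\dep(e)}\big(18\Delta b^2\varepsilon^{1/5}\big)^k=4\cdot2^{-\dep(e)}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:weak}
Let the links be weak and $N_e\leq N$ for all $e$. Suppose that, for some integer $B\geq1$, there is a cutset containing at most $B(j+1)$ edges of depth at most $j$, for each $j\geq0$. Then
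\[
\E H(\rho_S)\leq128\,B\log(2N^B).
\]
\end{proposition}

\begin{proof}
Sever, one after another, the edges of the cutset which have depth greater than $j$, and call the resulting vector $\Psi^{(j)}$. By Lemma \ref{lem:sever} and the triangle inequality,
\[
\E\,\delta(\Psi,\Psi^{(j)})\leq\sum_{k>j}4B(k+1)2^{-k}=4B(j+3)2^{-j}.
\]
By \eqref{eq:rank}, $\Psi^{(j)}$ has Schmidt rank at most $N^{B(j+1)}$. Let $\lambda_1\geq\lambda_2\geq\cdots$ be the eigenvalues of $\rho_S$. By the Eckart--Young theorem, those of index greater than $N^{B(j+1)}$ sum to at most $\delta(\Psi,\Psi^{(j)})^2\leq\delta(\Psi,\Psi^{(j)})$.

Let block $0$ consist of the indices $i\leq N^B$, and block $j\geq1$ of the indices $N^{Bj}<i\leq N^{B(j+1)}$. The sum $w_j$ of the eigenvalues in block $j$ satisfies $\E w_j\leq8B(j+2)2^{-j}$ for all $j\geq0$. Put $\mu_i=(2N^B)^{-(j+1)}$ for $i$ in block $j$, so that $\sum_i\mu_i\leq1$. Gibbs' inequality gives
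\[
H(\rho_S)\leq-\sum_i\lambda_i\log\mu_i=\log(2N^B)\sum_{j\geq0}(j+1)w_j .
\]
Take expectations and use $\sum_{j\geq0}(j+1)(j+2)2^{-j}=16$.
\end{proof}

We apply this to the model of \cite{VPYL19} on the square $\Lambda=\{1,\dots,L\}^2$, $L\geq2$. The $4L$ edges leaving $\Lambda$ carry maximally entangled links of dimension $N\geq2$, and their terminals form a ring. All inner edges carry the same link $\phi\in\C^N\otimes\C^N$. Its R\'enyi entropy $h\in[0,\log N]$ is the parameter of the model.

\begin{theorem}[Entanglement transition]\label{thm:transition}
There are positive constants $h_0,h_1,C_1$, depending only on $a$ and $b$, with the following property. For all $N,L\geq2$ and every arc $S$ of consecutive terminals with $1\leq|S|\leq2L$,
\[
\E H(\rho_S)\ \begin{cases}\ \geq\ \min(|S|,L)\,(h-h_1)&\text{if }h\geq h_1,\\[2pt] \ \leq\ C_1\log N&\text{if }h\leq h_0 .\end{cases}
\]
\end{theorem}

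\begin{proof}
Let $h_1$ be the constant $C$ of Corollary \ref{cor:infinite} for $\Z^2$ and $r=3$. The rows and columns of $\Lambda$ are edge-disjoint paths between terminals. If $S$ contains no full side of the square, it lies within two adjacent sides, and $|S|$ of these paths join $S$ to $T$. If it contains a full side, it misses the opposite side, and at least $L$ of them do. So $|\partial S|\geq\min(|S|,L)$, and the first bound follows from Theorem \ref{thm:main}.

For the second bound we construct a cutset for Proposition \ref{prop:weak}. Label the faces touching $\Lambda$ by their lower left corners $(x,y)\in\{0,\dots,L\}^2$, and call $\min(x,y,L-x,L-y)$ the level of a face. The faces of level $0$ are the gaps between consecutive terminals. An edge bordering a face of level $k$ has depth at least $k$.

From a face of level $k<\lfloor L/2\rfloor$, one reaches level $k+1$ in at most two dual steps, each starting at level $k$. Any two faces of the top level $\lfloor L/2\rfloor$ are at most two steps apart. Climb in this way from the two gaps at the ends of $S$, and join the two walks at the top level. By planar duality, the edges crossed form a cutset. At most $6(j+1)$ of them have depth at most $j$. Proposition \ref{prop:weak} applies with $\Delta=4$ and $B=6$.
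\end{proof}

For any fixed $N$ with $\log N>h_1$, both regimes occur as $\phi$ moves from a product state to a maximally entangled one. The entropy of half of the ring is bounded in $L$ in the first regime and proportional to $L$ in the second. In the terminology of \cite{VPYL19}, which refers to the ring and not to the bulk, these are the area-law and volume-law phases.

\section{Perspectives and open questions}

We have shown that the min-cut formula for random tensor networks does not require the bond dimension to grow with the graph. It holds up to a bounded correction per unit area whenever the graph percolates. The constants we obtain are very large, whereas simulations on the square lattice place the threshold near $N=2$ \cite{LC21}. Theorem \ref{thm:transition} also leaves open whether the two phases are separated by a single critical point.

It would be interesting to identify the correction per unit area as the graph grows. It is the analogue at fixed $N$ of the constant $h_{\Gamma,S}$ of \cite{CNZ13}. For R\'enyi orders $q>2$, our results together with $H_q\geq H_2/2$ determine the entropy only up to a factor of two, and we expect the leading term to be $|\partial S|\log N$ there as well.

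Finally, we do not know whether percolation is necessary. If a graph of bounded degree has $p_c=1$, does a random tensor network on it lose all long-range entanglement, for every fixed $N$? A positive answer would tie the existence of the entangled phase to that of a percolation transition.

\end{document}
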